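\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Remark}{Remark}

\newcommand\bbR{\mathbb R}
\newcommand\bbC{\mathbb C}
\newcommand\bbZ{\mathbb Z}
\newcommand\RP{\mathbb{RP}}
\newcommand\CI{\mathcal C^{\infty}}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cF{\mathcal F}
\newcommand\hL{\widehat L}
\newcommand\pa{\partial}
\renewcommand\Im{\operatorname{Im}}
\newcommand\dv{\operatorname{div}}
\newcommand\tr{\operatorname{tr}}

\begin{document}
\title[Smoothing special Lagrangians in codimension two]{Smoothing of special Lagrangians along a double locus of codimension two}
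\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a closed immersed special Lagrangian of dimension $n\ge 3$ having two branches that meet cleanly along an oriented submanifold of codimension two. We determine when it is a limit of special Lagrangians in which the double locus is replaced by a family of necks $zw=\tau$. This happens exactly when, for each component of the double locus, one of two vanishing cycles, of dimensions $1$ and $n-1$, is non-zero in real homology. No hypothesis is made on the angles between the branches, and the ambient Calabi-Yau structure is kept fixed. As an application, we obtain embedded special Lagrangians diffeomorphic to $S^1\times S^2$ in the Ricci-flat Fermat quintic.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Special Lagrangian submanifolds of a Calabi-Yau manifold are calibrated \cite{HL}, and by a theorem of McLean \cite{McLean}, a closed one moves in a smooth moduli space whose dimension is its first Betti number. These moduli spaces are usually not compact, and a basic problem is to decide which singular special Lagrangians lie on their boundary. By Almgren's theorem \cite{Almgren}, the singular set of such a limit has codimension at least two. The simplest way to attain this bound is for two smooth branches to cross along a submanifold of codimension two. This is the singularity studied here.

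For isolated singularities, there is a well developed theory. Transverse double points satisfying an angle condition were smoothed by Butscher \cite{Butscher}, Y.-I.~Lee \cite{YLee}, D.~Lee \cite{DLee} and Joyce \cite{Joyce3,Joyce5} by gluing in the necks of Lawlor \cite{Lawlor}, and Joyce treated more general conical points. In these constructions, the necks have dimension at least three, and their potentials tend to constants along the ends.

In codimension two, the transverse model is a pair of special Lagrangian planes in $\bbC^2$. After a hyperK\"ahler rotation, they are the axes of complex coordinates $(z,w)$, and the necks are the hyperbolas
$$
 zw=\tau, \qquad \tau\in\bbC^*.
$$
Two things change. First, there are two real parameters, and only the necks with $\tau$ real are exact. Second, the potentials grow logarithmically, so the size of the neck at one point of the double locus is coupled to its size everywhere else.

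The closest earlier work consists of two preprints of Salur. The first \cite{Salur1} states a smoothing theorem for a connected immersed threefold whose branches meet orthogonally along a curve, and leaves open both the reducible case and the case of higher dimensions. The second \cite{Salur2} considers cyclic chains of orthogonally intersecting threefolds with a $\bbZ_m$-symmetry. More recently, the necks $\bbR\times\{zw=\tau\}$ and their logarithmic terms have played a central role in the work of Li \cite{Li} on uniqueness of tangent cones in $\bbC^3$, while Ye \cite{Ye} used families of exact necks of dimension at least three to build local examples with cylindrical tangent cones. None of these results is used below.

To state our theorem, let $(X,J,\omega,\Omega)$ be a compact almost Calabi-Yau manifold of complex dimension $n\ge3$, and let $\iota:L\to X$ be a special Lagrangian immersion of a closed manifold, not necessarily connected. Let $\Sigma=\bigsqcup_j\Sigma_j$ be a \emph{nodal locus} of $\iota$. This means that each $\Sigma_j$ is a closed connected oriented submanifold of dimension $n-2$ along which exactly two, globally distinguishable, branches meet cleanly (Definition~\ref{d.nodal}). Cutting $L$ along the two copies of $\Sigma_j$ and gluing the resulting circle bundles to each other gives a closed manifold $\hL$. It contains two vanishing cycles for each $j$, namely the circle bundle $S_j\to\Sigma_j$ and its fiber $\gamma_j$. A \emph{nodal smoothing} is a sequence of special Lagrangian immersions of $\hL$ which converges to $\iota$ and is modelled on hyperbolas transversally to $\Sigma$ (Definition~\ref{d.smoothing}).

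\begin{Theorem}\label{T.main}
The immersion $\iota$ has a nodal smoothing along $\Sigma$ if and only if, for every $j$, at least one of the classes
\begin{equation}\label{e.classes}
 [\gamma_j]\in H_1(\hL;\bbR),\qquad [S_j]\in H_{n-1}(\hL;\bbR)
\end{equation}
is non-zero. In this case, the smoothings can be chosen embedded near $\Sigma$, and embedded everywhere if $\iota$ has no other self-intersection.
\end{Theorem}

Theorem~\ref{t.glue} below is a more precise form of the existence statement. The criterion is purely topological. It is reminiscent of Friedman's condition for smoothing nodal Calabi-Yau threefolds \cite{Friedman}, and of Joyce's balancing condition for transverse double points \cite[\S~9.2]{Joyce5}.

The second class in \eqref{e.classes} can be read off the dual graph, which has a vertex for each component of $L$ and an edge for each $\Sigma_j$. Indeed, $[S_j]=0$ exactly when the corresponding edge separates.

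\begin{Corollary}\label{C.connected}
If the dual graph has no separating edge, for instance if $L$ is connected, then $\iota$ has a nodal smoothing. Moreover, if $n=3$, $L$ is connected and the self-intersection set consists of a nodal locus and finitely many transverse double points, then $\iota(L)$ is a limit of embedded special Lagrangians.
\end{Corollary}

The first class in \eqref{e.classes} accounts for the non-exact necks, which have no counterpart among Lawlor necks of higher dimension. They can join two special Lagrangians that meet along a single connected submanifold, without any change of the ambient structure. For an example, let $Q=\{z_0^5+\cdots+z_4^5=0\}\subset\mathbb{CP}^4$ carry its Ricci-flat metric, let $L_1\cong\RP^3$ be its real locus, and let $L_2$ be the image of $L_1$ under $\operatorname{diag}(1,1,1,\zeta,\zeta^{-1})$, where $\zeta=e^{2\pi i/5}$. Such pairs appear in \cite{BDLR,Alston}.

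\begin{Corollary}\label{C.quintic}
The union $L_1\cup L_2$ is a limit of embedded special Lagrangians of $Q$ diffeomorphic to $S^1\times S^2$.
\end{Corollary}

When the criterion fails, a smoothing may still be obtained by moving the complex structure. For a single transverse double point, Joyce's construction produces a connected sum on one side of a wall \cite[\S~9.3]{Joyce5}. In codimension two, we find one on both sides.

\begin{Theorem}\label{T.wall}
Let $L_1,L_2\subset X$ be closed connected embedded special Lagrangians whose intersection is a connected nodal locus. Let $(J_t,\omega,\Omega_t)$ be a smooth family of almost Calabi-Yau structures through $(J,\omega,\Omega)$ such that
$$
 \int_{L_1}\Im\Omega_t+\int_{L_2}\Im\Omega_t=0\quad\mbox{for all }t,\qquad \frac{d}{dt}\Big|_{t=0}\int_{L_1}\Im\Omega_t\ne0.
$$
Then for all small $t\neq0$, of either sign, there is an embedded special Lagrangian for $(J_t,\omega,\Omega_t)$ diffeomorphic to $\hL$, and these converge to $L_1\cup L_2$ as $t\to0$.
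\end{Theorem}

\begin{Remark}
The necessity in Theorem~\ref{T.main} concerns nodal smoothings only. We do not exclude other approximations, for instance ones in which a deformation of $L$ pulls the branches apart. We also do not treat non-orientable double loci, or those along which monodromy exchanges the branches.
\end{Remark}

Near $\Sigma$, the linearized equation is modelled on the Laplacian of $\bbR^{n-2}\times\{zw=1\}$, and the difficulty comes from low frequencies along $\Sigma$. For necks with $|\tau|$ of order $t$, these frequencies produce a non-local equation on $\Sigma$ for the parameter of the neck, whose leading coefficient is $\ell=\log(1/t)$. We solve this equation to finite order in powers of $\ell^{-1}$, as is customary in slender body theory \cite{Cox}. We then show with a barrier that the linearized operator has an inverse of norm $O(\ell^2)$ in a scale-invariant norm. Five orders in $\ell^{-1}$ are enough to close the argument. As in \cite{Joyce3}, the final correction is Hamiltonian, so only a scalar equation has to be solved.

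In \S~\ref{s.nodal}, we describe the geometry near a nodal locus. In \S~\ref{s.outer}, we solve the linearized equation on $L$ with prescribed poles. The gluing is carried out in \S~\ref{s.glue}. The obstruction is established in \S~\ref{s.nec}, where Theorems~\ref{T.main} and~\ref{T.wall} are deduced, and \S~\ref{s.ex} contains the examples. Appendix~\ref{s.app} records two variants of the Lagrangian neighborhood theorem.

\numberwithin{equation}{section}

\section{Nodal special Lagrangians}\label{s.nodal}

By an almost Calabi-Yau manifold, we mean a K\"ahler manifold with a nowhere vanishing holomorphic $n$-form $\Omega$. Set $\Theta=\Im\Omega$. There is a positive function $\psi$ on $X$ such that
$$
 \Omega|_N=\psi e^{i\vartheta}dV
$$
on every oriented Lagrangian $N$, where $\vartheta$ is the Lagrangian angle. We call $N$ \textbf{special} if $\vartheta=0$. Cotangent bundles carry the form $\sum dx^I\wedge d\xi_I$.

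Suppose that $N$ moves with velocity $J\alpha^\sharp+T$, where $\alpha$ is a $1$-form and $T$ is tangent to $N$. Since $Jv\lrcorner\,\Omega=i\,v\lrcorner\,\Omega$, Cartan's formula shows that $\Theta|_N$ changes at the rate
\begin{equation}\label{e.var}
 \dv(\psi\cos\vartheta\,\alpha^\sharp)\,dV+d(T\lrcorner\,\psi\sin\vartheta\,dV).
\end{equation}
The second term vanishes if $N$ is special.

\begin{definition}\label{d.nodal}
A \textbf{nodal locus} of $\iota:L\to X$ is a finite disjoint union $\Sigma$ of closed connected oriented submanifolds $\Sigma_j\subset X$ of dimension $n-2$ with the following properties. The set $\iota^{-1}(\Sigma_j)$ is the disjoint union of two submanifolds $\Sigma_j^{+}$ and $\Sigma_j^-$, each mapped diffeomorphically onto $\Sigma_j$, and at each point of $\Sigma_j$ the tangent planes of the two branches intersect exactly in $T\Sigma_j$.
\end{definition}

Let $\nu\to\Sigma$ be the normal bundle of $\Sigma^+=\bigsqcup\Sigma_j^+$ in $L$. With its induced metric and orientation, it is a Hermitian line bundle. We use the normal form of Po\'zniak \cite[\S~3.4]{Pozniak}, recalled in \cite[\S~2.2.2]{MW}: a neighborhood of $\Sigma$ in $X$ is symplectomorphic to a neighborhood of $\Sigma$ in $T^*\nu$, in such a way that the positive branch is the zero section and the negative branch is the conormal bundle of $\Sigma$.

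Local coordinates $y$ on $\Sigma$ and a local unitary frame of $\nu$ give coordinates $(y,q)$ on $\nu$, with $q\in\bbR^2=\bbC$, and dual coordinates $(\eta,p)$. The two branches are
$$
 \{\eta=0,\ p=0\}\qquad\mbox{and}\qquad\{\eta=0,\ q=0\}.
$$
A change of frame rotates $q$ and $p$ by the same angle, so $|q|$, $|p|$ and $\bar qp$ are globally defined. The Legendre map $(y,q;\eta,p)\mapsto(y,p;\eta,-q)$ does not depend on the frame either, and it identifies the same neighborhood with a neighborhood in the cotangent bundle of the negative branch. The tautological $1$-forms of these two cotangent charts are related by
\begin{equation}\label{e.legendre}
 \lambda_-=\lambda_+-d(q\cdot p).
\end{equation}
By Lemma~\ref{l.extend}, both charts extend to a single local symplectomorphism $\Psi_0$, from a neighborhood of the zero section of $T^*L$ to $X$, which restricts to $\iota$. Graphs of $1$-forms on $L$ are always taken with respect to $\Psi_0$.

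To treat the branches together, we write $z=q$ near $\Sigma^+$ and $z=p$ near $\Sigma^-$, and we set $z=re^{i\theta}$. These coordinates are defined in tubes $\{r<r_1\}$. We extend $r$ to a smooth positive function on
$$
 L^\circ=L\setminus\iota^{-1}(\Sigma)
$$
with $r\ge r_1$ outside the tubes.

Let $\xi$ be a closed $1$-form, and let $H=(\pa_I\xi_J)$ in the coordinates $x=(y,z)$. Orient the graph of $\xi$ by its projection to $L$. On this graph,
\begin{equation}\label{e.G}
 \Theta=\cG(x,\xi,H)\,|dx|,\qquad \dv(\psi\cos\vartheta\,\nabla u)\,dV=\pa_I\big(c^{IJ}(x,\xi,H)\,\pa_Ju\big)\,|dx|.
\end{equation}
Here $c^{IJ}=\psi\cos\vartheta\sqrt{\det g}\,g^{IJ}$, where $g$ is the induced metric. The functions $\cG$ and $c^{IJ}$ are smooth, and $\cG(x,0,0)=0$. If $(x,\xi,H)$ describes a special Lagrangian plane, then \eqref{e.var}, applied in the tangent space, shows that
\begin{equation}\label{e.dG}
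 \pa_H\cG\cdot H'=c^{IJ}H'_{IJ}\quad\mbox{for every symmetric }H'.
\end{equation}
Define $\mu$ on $\Sigma$ by $\mu\,|dy|=\psi\,dV_\Sigma$. The next lemma explains why the angles between the branches will play no role.

\begin{lemma}\label{l.model}
Let $H$ be a symmetric matrix whose non-zero entries all lie in the $z$-block. On both branches,
\begin{equation}\label{e.trace}
 \cG((y,0),0,H)=\mu(y)\tr H.
\end{equation}
If $\tr H=0$, then the corresponding plane is special and $c^{z_iz_k}((y,0),0,H)=\mu(y)\delta_{ik}$.
\end{lemma}
\begin{proof}
The left side of \eqref{e.trace} is the sum of a constant, a linear function of $H$ and a multiple of the determinant of the $z$-block. The constant and the coefficient of the determinant are the values of $\Theta$ on the two branches, so they vanish. By \eqref{e.dG}, the linear part is
$$
 \mu\,(\det m)^{-1/2}\,m^{ik}H_{z_iz_k},\qquad m^{ik}=g(dz_i,dz_k).
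$$
On the positive branch, $m$ is the identity, which proves \eqref{e.trace} there.

A plane with invertible $z$-block $H$ in the positive chart has $z$-block $-H^{-1}$ in the negative chart. This operation preserves trace-free $2\times2$ matrices. Thus, on the negative branch, $m^{ik}H_{z_iz_k}$ vanishes whenever $\tr H=0$. Hence $m$ is a multiple of the identity, and \eqref{e.trace} follows again.

Finally, the trace-free matrices form a connected set containing $0$, so the planes they describe have $\vartheta=0$. The formula for $c^{z_iz_k}$ then follows from \eqref{e.dG} and \eqref{e.trace}.
\end{proof}

For $\tau=a+ib\ne0$, the graph of $d(a\log|q|+b\arg q)$ is
$$
 C_\tau=\{\eta=0,\ \bar qp=\tau\}.
$$
By Lemma~\ref{l.model}, this defines a special Lagrangian $C_\tau(y)\subset T_yX$ for each $y\in\Sigma$. It is the product of $T_y\Sigma$ with a hyperbola. Its \textbf{waist} $\{|q|=|p|\}$ is the product of $T_y\Sigma$ with a circle, which we call the waist circle.

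Let $\hL$ be obtained from $L$ by replacing $\Sigma_j^+$ and $\Sigma_j^-$ by their normal circle bundles and identifying the two via $q/|q|=p/|p|$. This is the manifold underlying the Lagrangian surgery along a clean intersection \cite{MW}. It contains the circle bundle $S_j\to\Sigma_j$, with fiber $\gamma_j$. Since $C_1$ is special in both charts, the orientation of $L$ extends to $\hL$. The immersion $\iota$ and the projections $S_j\to\Sigma_j$ define a continuous map $\pi:\hL\to X$ with $\pi_*[\hL]=\iota_*[L]$.

\begin{definition}\label{d.smoothing}
A \textbf{nodal smoothing} of $\iota$ along $\Sigma$ is a sequence of special Lagrangian immersions $f_k:\hL\to X$ such that:
\begin{enumerate}
\item $f_k\to\pi$ uniformly, and smoothly on compact subsets of $\hL\setminus\bigcup_jS_j$;
\item for each $j$, there are scales $\epsilon_k\to0$ and a continuous function $\tau_j:\Sigma_j\to\bbC^*$ with the following property. Let $y_k\to y$ in $\Sigma_j$ and magnify $X$ by $\epsilon_k^{-1}$ about $y_k$. Then the images under $f_k$ of $\hL$, of $S_j$ and of the fiber of $S_j$ over $y_k$ converge smoothly on compact sets, with multiplicity one, to $C_{\tau_j(y)}(y)$, to its waist and to its waist circle respectively.
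\end{enumerate}
\end{definition}

\section{Harmonic $1$-forms with poles along the nodal locus}\label{s.outer}

Away from $\Sigma$, our smoothings will be close to graphs of closed $1$-forms on $L^\circ$ with simple poles. We construct these forms now. For a tensor $f$ on a subset of $L^\circ$ and a positive weight $W$, we write
$$
 f=O_*(W)\qquad\mbox{if}\qquad r^k|\nabla^kf|\le C_kW\ \mbox{ for all }k\ge0.
$$

Fix $\kappa\in H^1(\hL;\bbR)$ and set $b_j=\kappa(\gamma_j)/2\pi$. The restriction of $\kappa$ to $S_j$ has a closed rotation-invariant representative. Choose a representative of $\kappa$ which is the pull-back of this form in a collar of $S_j$. It defines a closed $1$-form $\sigma$ on $L^\circ$. In a local frame of $\nu$, we have
\begin{equation}\label{e.sigma}
 \sigma=b_j\,d\theta+\beta_j\qquad\mbox{in the tubes around }\Sigma_j^{+}\mbox{ and }\Sigma_j^-,
\end{equation}
where $\beta_j$ is a closed $1$-form in the variables $y$, \emph{the same on both branches}.

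Fix also $\varphi\in\CI(L)$ and real numbers $A_j$ such that
\begin{equation}\label{e.balance}
 \sum_{\Sigma_j^+\subset L'}A_j-\sum_{\Sigma_j^-\subset L'}A_j=\int_{L'}\varphi\,dV\qquad\mbox{for each component }L'\mbox{ of }L.
\end{equation}
Let $\mathcal A$ be the affine space of functions $a\in\CI(\Sigma)$ with $2\pi\int_{\Sigma_j}a\,\psi\,dV=A_j$ for all $j$. Functions on $\Sigma$ are pulled back to the tubes without further notice.

\begin{proposition}\label{p.outer}
For each $a\in\mathcal A$, there is a function $G\in\CI(L^\circ)$ such that $\alpha=\sigma+dG$ satisfies
\begin{equation}\label{e.outer}
 \dv(\psi\alpha^\sharp)=-\varphi\quad\mbox{on }L^\circ
\end{equation}
and such that, near $\Sigma^\pm$,
\begin{equation}\label{e.exp}
 G=\pm a\log r+G_\pm+w_\pm,\qquad G_\pm\in\CI(\Sigma),\quad w_\pm=O_*(r^{1/2}).
\end{equation}
The maps $a\mapsto G_\pm$ are affine and continuous for the $\CI$-topology, and the bounds on $\alpha$ and $w_\pm$ are uniform for $a$ in bounded sets.
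\end{proposition}
\begin{proof}
Let $G_0$ be equal to $\pm a\log r$ near $\Sigma^\pm$, cut off by a fixed function of $r$. On $L^\circ$, set
$$
 f=-\varphi-\dv\big(\psi(\sigma+dG_0)^\sharp\big).
$$
On $L$, we have $c^{z_iz_k}=\mu\delta_{ik}+O(r)$ by Lemma~\ref{l.model}. Since $\log r$ and $\theta$ are harmonic in $z$, the terms of order $r^{-2}$ cancel in $f$. Thus $f$ and all its $y$-derivatives are $O_*(r^{-1})$, and in particular they lie in $L^{4/3}$.

As $\epsilon\to0$, the flux of $\psi(\sigma+dG_0)^\sharp$ out of the tube of radius $\epsilon$ around $\Sigma_j^\pm$ tends to $\pm2\pi\int_{\Sigma_j}a\mu\,|dy|=\pm A_j$. By the divergence theorem and \eqref{e.balance}, $f$ has integral zero on each component of $L$. Hence there is a unique $v\in W^{2,4/3}(L)$, of mean zero on each component, such that $\dv(\psi\nabla v)=f$. We take $G=G_0+v$.

Now differentiate the equation for $v$ in $y$. The commutator with $\pa_y^\beta$ involves only $\pa_y^{\beta'}\nabla^kv$ with $|\beta'|<|\beta|$ and $k\le2$. Difference quotients and local $W^{2,4/3}$-estimates therefore give $\pa_y^\beta v\in W^{2,4/3}_{\rm loc}$ for all $\beta$, by induction. So $v$ is a smooth function of $y$ with values in $W^{2,4/3}$ of a disc in the $z$-plane, and this space embeds in $C^{0,1/2}$. It follows that $G_\pm:=v|_{\Sigma^\pm}$ is smooth and that $w_\pm:=v-G_\pm$ is $O(r^{1/2})$.

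Since $\dv(\psi\nabla w_\pm)=O_*(r^{-1})$, Schauder estimates on balls of radius $r/2$ give $w_\pm=O_*(r^{1/2})$. The construction is affine in $a$, and each estimate involves finitely many derivatives of $a$, which proves the last assertion.
\end{proof}

\section{Smoothing of the nodal locus}\label{s.glue}

To cover Theorems~\ref{T.main} and~\ref{T.wall} at once, we consider a smooth family $(J_t,\omega,\Omega_t)$, $t\ge0$, of almost Calabi-Yau structures, equal to $(J,\omega,\Omega)$ at $t=0$. It may be constant. Put $\Theta_t=\Im\Omega_t$ and define $\varphi$ by
$$
 \pa_t|_{t=0}\,\iota^*\Theta_t=\varphi\,dV.
$$
The charts of \S~\ref{s.nodal} remain those constructed for $t=0$, while $\cG$ and $c^{IJ}$ acquire a smooth dependence on $t$.

\begin{assumption}\label{a.main}
The manifold $\hL$ is connected, $\Sigma$ is not empty, and $\int_L\iota^*\Theta_t=0$ for all $t$. We are given $\kappa\in H^1(\hL;\bbR)$ and numbers $A_j$ satisfying \eqref{e.balance}, such that
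$$
 (A_j,\kappa(\gamma_j))\ne(0,0)\qquad\mbox{for all }j.
$$
\end{assumption}

Let $a^0$ be the locally constant element of $\mathcal A$, and let $b$ be the function equal to $b_j$ on $\Sigma_j$. By assumption, $a^0+ib$ vanishes nowhere.

\begin{theorem}\label{t.glue}
Under Assumption~\ref{a.main}, for every small $t>0$ there is an immersion $f_t:\hL\to X$ which is special Lagrangian for $(J_t,\omega,\Omega_t)$. As $t\to0$, conditions (1) and (2) of Definition~\ref{d.smoothing} hold with scale $\sqrt t$ and $\tau_j=(a^0+ib)|_{\Sigma_j}$. The map $f_t$ is an embedding near $\Sigma$, and it is an embedding if $\iota$ is injective on $L^\circ$.
\end{theorem}

The proof occupies the rest of this section. Throughout, $t$ is small, constants are independent of $t$, and
$$
 \ell=\log(1/t),\qquad R=t^{1/4},\qquad \delta=\tfrac12\min|a^0+ib|^{1/2}.
$$

\subsection*{Step 0: The neck seen from the two branches}

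Let $a\in\mathcal A$ be uniformly close to $a^0$, and let $G_\pm$ be given by Proposition~\ref{p.outer}. In the positive chart, let $Z$ be the Lagrangian graph over $\{q\ne0\}$ of
\begin{equation}\label{e.Zplus}
 t\big(\sigma+d(a\log r+G_+)\big).
\end{equation}
By \eqref{e.sigma}, we have on $Z$
\begin{equation}\label{e.hyp}
 \bar qp=t(a+ib).
\end{equation}
Hence $Z$ is also a graph over $\{p\neq0\}$ in the negative chart. On each $\Sigma_j$, set
$$
 h(a)=\int_{a^0}^{a}\log|s+ib|\,ds.
$$

\begin{lemma}\label{l.leg}
In the negative chart, $Z$ is the graph of
\begin{equation}\label{e.Zminus}
 t\big(\sigma+d(-a\log r+G_+-\ell a+h(a))\big).
\end{equation}
\end{lemma}
\begin{proof}
The form in question is the restriction of $\lambda_-$ to $Z$, while \eqref{e.Zplus} is the restriction of $\lambda_+$. By \eqref{e.hyp},
$$
 q\cdot p=ta,\qquad \log|q|=-\ell+\log|a+ib|-\log|p|,\qquad \arg q=\arg p-\arg(a+ib).
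$$
Substitute these in \eqref{e.legendre} and \eqref{e.sigma}. The result is \eqref{e.Zminus}, because
$$
 d\big(a\log|a+ib|-b\arg(a+ib)-a\big)=\log|a+ib|\,da=dh(a). \qedhere
$$
\end{proof}

\subsection*{Step 1: Choosing the size of the neck}

By \eqref{e.exp}, the neck matches the graph of $t\alpha$ on the positive branch. On the negative branch, the mismatch is $t\,de$, where
\begin{equation}\label{e.mismatch}
 e=\cK(a)-\ell(a-a^0),\qquad \cK(a)=\Pi\big(G_+-G_-+h(a)\big),
\end{equation}
and $\Pi$ subtracts on each $\Sigma_j$ the mean with respect to $\psi\,dV$. Here we used that $\Pi a=a-a^0$. The equation $e=0$ is the non-local equation mentioned in the introduction. We only need to solve it approximately.

\begin{proposition}\label{p.match}
There is $a=a_t\in\mathcal A$ such that $a-a^0=O(\ell^{-1})$ and $e=O(\ell^{-5})$ in every $C^k$-norm.
\end{proposition}
\begin{proof}
Consider a bounded subset of $\mathcal A$ whose elements are uniformly close to $a^0$. By Proposition~\ref{p.outer}, $\cK$ is bounded on this set, and for each $k$ there is $k'$ such that
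$$
 \|\cK(a)-\cK(a')\|_{C^k}\le C\|a-a'\|_{C^{k'}}.
$$
Starting from $a^0$, define $a^{m+1}=a^0+\ell^{-1}\cK(a^m)$. These functions belong to $\mathcal A$, since $\cK$ takes values in functions of mean zero. By induction, $a^{m+1}-a^m=O(\ell^{-m-1})$ in every $C^k$-norm. For $a=a^5$, we get $e=\ell(a^6-a^5)=O(\ell^{-5})$.
\end{proof}

\subsection*{Step 2: The approximate solution}

Fix this function $a$. Let $\chi$ be a cut-off function of $r/R$ equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$. Put $e_+=0$ and $e_-=e$. Define a closed $1$-form $\alpha_t$ on $L^\circ$ by $\alpha_t=\alpha$ for $r\ge 2R$ and by
\begin{equation}\label{e.alphat}
 \alpha_t=\sigma+d\big(\pm a\log r+G_\pm+(1-\chi)w_\pm+\chi e_\pm\big)\qquad\mbox{near }\Sigma^\pm.
\end{equation}
Consider the graph of $\xi=t\alpha_t$ over $\{r>\delta\sqrt t\}$. By Lemma~\ref{l.leg} and \eqref{e.mismatch}, its parts over $\{r\le R\}$ on the two branches are both open pieces of $Z$. By \eqref{e.hyp}, they overlap in a region where $|q|$ and $|p|$ are comparable to $\sqrt t$. Identifying them there gives a closed immersed Lagrangian $N_t$.

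Since $a+ib$ is close to $a^0+ib$, its argument has a global branch, and $N_t$ is diffeomorphic to $\hL$. We choose the diffeomorphism to preserve $y$ in the tubes, to map $S_j$ onto $N_t\cap\{|q|=|p|\}$, and to agree with the graph parametrization for $r\ge2R$. Then the resulting maps $\hL\to X$ converge uniformly to $\pi$.

On $N_t$, let $\rho=\max(|q|,|p|)$ over the tubes and $\rho=r$ elsewhere. On the graph over either branch, $r\le\rho\le Cr$. Moreover, by \eqref{e.hyp}, each point lies on a graph for which
\begin{equation}\label{e.rho}
 r=\rho\ge\tfrac32\delta\sqrt t\quad\mbox{at that point}.
\end{equation}

In the tubes, write $H=(\pa_I\xi_J)=H^0+H^1$, where $H^0$ is the $z$-block of the Hessian of $t(\pm a\log r+b\theta)$. From \eqref{e.alphat} and Propositions~\ref{p.outer} and~\ref{p.match}, we read off that
\begin{equation}\label{e.bounds}
 \begin{gathered}
 \xi=O_*(tr^{-1}),\qquad \tr H^0=0,\qquad H^0,\ \pa_yH^0=O_*(tr^{-2}),\\
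 H^1=O_*(tr^{-3/2}+t\ell^{-5}R^{-2}).
 \end{gathered}
\end{equation}
Since $t\le Cr^2$ and $tR^{-2}=\sqrt t$, this implies
\begin{equation}\label{e.bounds2}
 \xi=O_*(r),\qquad H^0,\ \pa_yH^0=O_*(1),\qquad H^1=O_*(r^{1/2}).
\end{equation}
Thus the graphs have bounded slope. After magnification by $\rho(x)^{-1}$, a ball of fixed radius about any $x\in N_t$ has uniformly bounded geometry to all orders, both intrinsically and extrinsically.

From now on, $N_t$ carries the metric induced by $(J_t,\omega)$. Write $\Theta_t|_{N_t}=E_t\,dV$.

\begin{proposition}\label{p.error}
We have $E_t=O_*(t\ell^{-5}r^{-2})$ on each graph. The Lagrangian angle of $N_t$ is $O(\ell^{-5})$, and $\int_{N_t}E_t\,dV=0$.
\end{proposition}
\begin{proof}
For $r\ge2R$, expand $\cG$ to first order in $(t,\xi,H)$ at $(0,0,0)$. By \eqref{e.var} and \eqref{e.outer}, the linear term is a multiple of $\dv(\psi\alpha^\sharp)+\varphi=0$. The remainder is $O_*(t^2r^{-4})$, and $tr^{-2}\le\sqrt t$ in this region.

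For $r\le2R$, use that $\cG$ vanishes when $t$, $\xi$ and $H$ do. This gives
$$
 \cG(t,(y,z),\xi,H)=\cG(0,(y,0),0,H^0)+O_*\big(t+tr^{-1}+tr^{-3/2}+t\ell^{-5}R^{-2}\big),
$$
where the term $tr^{-1}$ accounts both for $\xi$ and for the replacement of $z$ by $0$. The first term on the right vanishes by Lemma~\ref{l.model}. The rest is $O_*(t(R^{1/2}+\ell^{-5})r^{-2})$. This proves the estimate on $E_t$.

In particular, $\sin\vartheta=O(\ell^{-5})$. Each component of $\{r>\delta\sqrt t\}$ contains a fixed open set on which $\vartheta\to0$, so $\vartheta=O(\ell^{-5})$ everywhere. Finally, $N_t$ is homotopic to $\pi$, so it is homologous to $\iota_*[L]$, and $\Theta_t$ is closed with integral zero on this class.
\end{proof}

\subsection*{Step 3: Inverting the linearized operator}

Let
$$
 \cL u=\dv(\psi\cos\vartheta\,\nabla u)\qquad\mbox{on }N_t.
$$
For $x\in N_t$, let $B_x$ be the ball of radius $c\rho(x)$, for a fixed small $c$, with the metric $\rho(x)^{-2}g$. We use the norms
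$$
 \|u\|=\sup_x\|u\|_{C^{2,1/2}(B_x)},\qquad \|f\|'=\sup_x\rho(x)^2\|f\|_{C^{0,1/2}(B_x)}.
$$
Proposition~\ref{p.error} says that $\|E_t\|'\le Ct\ell^{-5}$. We begin with a barrier.

\begin{lemma}\label{l.barrier}
There are constants $K,r_0,c_1>0$ such that the decreasing function
$$
 B(r)=-\tfrac12s^2-K\ell r^{1/2},\qquad s=\log\big(r/(\delta\sqrt t)\big),
$$
satisfies $|B|\le C\ell^2$ and $\cL B\le-c_1r^{-2}$ on the graph over $\{\delta\sqrt t<r\le r_0\}$ in either branch.
\end{lemma}
\begin{proof}
Let $c_0^{IJ}=c^{IJ}(0,(y,0),0,H^0)$. By \eqref{e.bounds2}, the coefficients in \eqref{e.G} satisfy $c^{IJ}=c_0^{IJ}+O_*(r^{1/2})$, and $\pa_yc_0^{IJ}$ is bounded. By Lemma~\ref{l.model}, $c_0^{z_iz_k}=\mu(y)\delta_{ik}$. As $B$ does not depend on $y$, it follows that
$$
 \big|\pa_I(c^{IJ}\pa_JB)-\mu\Delta_zB\big|\le C_0r^{1/2}\big(|B''|+|B'|/r\big),
$$
with $C_0$ independent of $K$. Since $0<s\le\ell$, we have
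$$
 r^2\Delta_zB=-1-\tfrac14K\ell r^{1/2},\qquad r^2\big(|B''|+|B'|/r\big)\le3\ell+K\ell r^{1/2}.
$$
Therefore
$$
 r^2\pa_I(c^{IJ}\pa_JB)\le-\mu-\ell r^{1/2}\big(\tfrac14\mu K-3C_0-C_0Kr^{1/2}\big).
$$
Cover $\Sigma$ by finitely many coordinate patches, and let $\mu_0>0$ be a lower bound for $\mu$. If $K=24C_0/\mu_0$ and $C_0r_0^{1/2}\le\mu_0/8$, the last bracket is non-negative. The lemma follows, since $dV$ is comparable to $|dx|$.
\end{proof}

\begin{proposition}\label{p.linear}
There is a linear operator $P$, defined on the functions $f\in C^{0,1/2}(N_t)$ of integral zero, such that $\cL Pf=f$ and
$$
 \|Pf\|\le C\ell^2\|f\|'.
$$
\end{proposition}
\begin{proof}
Let $T=\{\rho\le r_0\}$ and $Y=\{\rho\ge r_0/2\}$. The components of $Y$ correspond to those of $L$, and their geometry converges smoothly as $t\to0$. Since $N_t$ is connected, $\cL u=f$ has a unique solution $u=Pf$ with mean zero on a chosen component of $Y$. We may assume that $f\ne0$.

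We first use the maximum principle on $T$. Let $\Lambda=2\|f\|'/c_1$, and suppose that $\pm u-\Lambda B(\rho)$ attains its maximum over $T$ at an interior point $x$. Choose a graph on which $r(x)=\rho(x)$, as in \eqref{e.rho}. Since $r\le\rho$ and $B$ is decreasing, the function $\pm u-\Lambda B(r)$ also has a local maximum at $x$. This is impossible, since $\cL(\pm u-\Lambda B(r))>0$ by Lemma~\ref{l.barrier}. Hence
$$
 \sup_T|u|\le\sup_{\pa T}|u|+C\ell^2\|f\|'.
$$
Combining this with interior elliptic estimates on $Y$, we get
\begin{equation}\label{e.sup}
 \sup_{N_t}|u|\le C\big(\|u\|_{L^2(Y)}+\ell^2\|f\|'\big).
\end{equation}

Next, let $\bar u_j^\pm$ be the average of $u$, with respect to $\mu\,|dy\,d\theta|$, over the boundary component of $T$ surrounding $\Sigma_j^\pm$. Join these two boundary components by following the ray $(y,\theta)$ of the positive branch down to the waist, and then the ray $(y,\theta+\arg(a+ib))$ of the negative branch outwards. By \eqref{e.hyp}, these two rays meet. The correspondence between their end points preserves $\mu\,|dy\,d\theta|$. Along them, $|\pa_su|\le Cr|\nabla u|$, the variable $s$ ranges over intervals of length at most $\ell$, and $dV$ is comparable to $r^2|ds\,dy\,d\theta|$. By the Cauchy-Schwarz inequality,
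$$
 |\bar u_j^+-\bar u_j^-|\le C\ell^{1/2}\|\nabla u\|_{L^2(N_t)}.
$$
The Poincar\'e and trace inequalities on the components of $Y$, together with the connectedness of the dual graph, now give
\begin{equation}\label{e.poincare}
 \|u\|_{L^2(Y)}\le C\ell^{1/2}\|\nabla u\|_{L^2(N_t)}.
\end{equation}

Finally, $\int_{N_t}\rho^{-2}dV\le C\ell$, so integration by parts yields
\begin{equation}\label{e.energy}
 \|\nabla u\|^2_{L^2(N_t)}\le C\Big|\int_{N_t}fu\,dV\Big|\le C\ell\,\|f\|'\sup|u|.
\end{equation}
From \eqref{e.sup}, \eqref{e.poincare} and \eqref{e.energy},
$$
 \sup|u|\le C\ell\big(\|f\|'\sup|u|\big)^{1/2}+C\ell^2\|f\|',
$$
so that $\sup|u|\le C\ell^2\|f\|'$. Schauder estimates on the balls $B_x$ complete the proof.
\end{proof}

\subsection*{Step 4: Proof of Theorem~\ref{t.glue}}

\begin{proof}
Let $\Psi$ be the Lagrangian neighborhood of $N_t$ given by Lemma~\ref{l.uniform}. Since $\rho^2\ge ct$, the map $\Psi\circ du$ is a Lagrangian immersion whenever $\|u\|\le c't$, for a small constant $c'$. Write
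$$
 (\Psi\circ du)^*\Theta_t=\cF(u)\,dV,\qquad \cF(u)=E_t+\cL u+\mathcal Q(u).
$$
By \eqref{e.var}, $\cL$ is the linearization of $\cF$ at $0$. On $B_x$, the function $\cF(u)$ depends smoothly, with uniform bounds, on the first and second derivatives of $\rho(x)^{-2}u$ in the magnified metric. Hence
$$
 \|\mathcal Q(u)-\mathcal Q(v)\|_{C^{0,1/2}(B_x)}\le C\rho(x)^{-4}(\|u\|+\|v\|)\|u-v\|,
$$
and so
\begin{equation}\label{e.quad}
 \|\mathcal Q(u)-\mathcal Q(v)\|'\le Ct^{-1}(\|u\|+\|v\|)\|u-v\|.
\end{equation}

Since $\Theta_t$ is closed, $\cF(u)$ has the same integral as $E_t$, namely zero. Thus $\mathcal Q(u)$ has integral zero as well, and we can consider the map
$$
 u\longmapsto-P\big(E_t+\mathcal Q(u)\big).
$$
By Propositions~\ref{p.error} and~\ref{p.linear}, $\|PE_t\|\le C_1t\ell^{-3}$. By \eqref{e.quad}, the map has Lipschitz constant $O(\ell^{-1})$ on the ball $\|u\|\le2C_1t\ell^{-3}$. It therefore has a fixed point $u$ in this ball, and $\cF(u)=0$. Elliptic regularity on the balls $B_x$ shows that $u$ is smooth, and that all derivatives of $\rho(x)^{-2}u$ in the magnified metric tend to zero uniformly in $x$.

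Let $f_t$ be $\Psi\circ du$, parametrized by $\hL$ as in Step 2. Its Lagrangian angle is small and has vanishing sine, so $f_t$ is special Lagrangian. Condition (1) of Definition~\ref{d.smoothing} is clear. Where $\rho=O(\sqrt t)$, the manifold $N_t$ satisfies \eqref{e.hyp} with $a\to a^0$ smoothly, and $\eta=O(t\ell)=o(\sqrt t)$. This gives condition (2).

It remains to check embeddedness. On the graph over the negative branch, $|q||p|\le Ct$ by \eqref{e.bounds}. A point of this graph with $|q|>\delta\sqrt t$ thus has $|p|=O(\sqrt t)$. It then lies in $Z$, hence in the graph over the positive branch. So near $\Sigma$, the part of $N_t$ in $\{|q|>\delta\sqrt t\}$ is a single graph of bounded slope, and the same holds with $p$ in place of $q$. By \eqref{e.rho}, the ambient ball of radius $c\rho(x)$ about any point $x\in N_t$ near $\Sigma$ meets $N_t$ only in one such graph. The perturbation moves points by $o(\rho)$ and tangent planes by $o(1)$, so $f_t$ is an embedding near $\Sigma$. Elsewhere, $f_t$ converges smoothly to $\iota$, which gives the last assertion.
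\end{proof}

\begin{remark}
The final correction has relative size $O(\ell^{-3})$ at the neck. The proof therefore shows that the parameter of the neck over $y\in\Sigma$ is
$$
 t\big(a^0+ib+\ell^{-1}\cK(a^0)(y)+O(\ell^{-2})\big).
$$
It is locally constant to leading order, and its first correction is determined by the regular parts $G_\pm$ of a potential defined on all of $L$.
\end{remark}

\section{The homological obstruction and the main results}\label{s.nec}

The two components of $\tau$ are the periods of $\omega$ and $\Theta$ on small chains filling the two vanishing cycles. This leads to the converse of Theorem~\ref{t.glue}.

\begin{proposition}\label{p.nec}
If $\iota$ has a nodal smoothing, then for each $j$, the classes \eqref{e.classes} are not both zero.
\end{proposition}
\begin{proof}
Suppose that both vanish for some $j$, and write $\tau=\tau_j$.

Fix $y\in\Sigma_j$. Let $\gamma$ be the fiber of $S_j$ over $y$, and let $D_k$ be the geodesic cone from $y$ over $f_k(\gamma)$. On the waist circle of $C_{\tau(y)}$, we have $p\cdot dq=\Im\tau(y)\,d\theta$. Hence
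\begin{equation}\label{e.flux1}
 \int_{D_k}\omega=\pm2\pi\epsilon_k^2\big(\Im\tau(y)+o(1)\big).
\end{equation}
By hypothesis, $m\gamma=\pa\Gamma$ for some integer $m\neq0$ and some chain $\Gamma$ in $\hL$. Consider the cycles $mD_k-f_k(\Gamma)$. For $k$ and $k'$ large, $f_k$ and $f_{k'}$ are joined by a short homotopy. The difference of the corresponding cycles is then homologous to a cycle in a small ball about $y$, so it is null-homologous. Since $f_k^*\omega=0$, the number $\int_{D_k}\omega$ is thus independent of $k$ for $k$ large. It tends to zero, so it is zero. By \eqref{e.flux1}, $\Im\tau(y)=0$. Therefore $\tau$ is real, and being continuous and nowhere zero, it has constant sign on $\Sigma_j$.

Now let $D'_k$ be the $n$-dimensional current swept out by the geodesic segments joining the points of $f_k(S_j)$ to their nearest points in $\Sigma_j$. Its boundary is $f_k(S_j)$, because $\dim\Sigma_j=n-2$. After magnification about $y_k\to y$, it converges to the part $|q|^2\le|\tau(y)|$ of the plane
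$$
 \{\eta=0,\ p=\operatorname{sign}(\tau)\,q\}.
$$
By \eqref{e.trace}, $\Theta$ restricts to $2\operatorname{sign}(\tau)\,\mu\,|dy\,dq|$ on this plane. As the convergence holds for every convergent sequence $y_k$, it is uniform along $\Sigma_j$, and
\begin{equation}\label{e.flux2}
 \int_{D'_k}\Theta=\pm2\pi\epsilon_k^2\Big(\int_{\Sigma_j}\tau\,\psi\,dV+o(1)\Big).
\end{equation}
This is non-zero for $k$ large. On the other hand, a multiple of $S_j$ bounds in $\hL$, we have $f_k^*\Theta=0$, and a thin neighborhood of $\Sigma_j$ has no homology in degree $n$. The argument used for $D_k$ thus shows that $\int_{D'_k}\Theta=0$ for $k$ large, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
Necessity is Proposition~\ref{p.nec}. For sufficiency, we treat the components of $\hL$ separately, leaving unchanged those which contain no $S_j$. So suppose that $\hL$ is connected.

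A real vector space is not a finite union of proper subspaces. Hence there are classes $\kappa\in H^1(\hL;\bbR)$ and $\kappa'\in H^{n-1}(\hL;\bbR)$ such that $\kappa(\gamma_j)\neq0$ whenever $[\gamma_j]\ne0$, and $\kappa'(S_j)\ne0$ whenever $[S_j]\ne0$. Orient $S_j$ as the boundary of its positive side, and set $A_j=\kappa'(S_j)$. Stokes' theorem, on each piece of $\hL$ cut along the $S_j$, gives \eqref{e.balance} with $\varphi=0$. Thus Assumption~\ref{a.main} holds for the constant family, and Theorem~\ref{t.glue} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.connected}]
If the edge $j$ does not separate the dual graph, then some loop in $\hL$ crosses $S_j$ exactly once, so $[S_j]\ne0$. This proves the first statement.

For the second, smoothing the nodal locus gives connected immersed special Lagrangian threefolds. They are embedded near $\Sigma$ and converge smoothly to $\iota$ elsewhere, so their only self-intersections are transverse double points. By \cite[Corollary~9.6]{Joyce5}, a compact connected immersed special Lagrangian threefold with transverse self-intersections in an almost Calabi-Yau threefold is a limit of embedded ones. A diagonal sequence gives the result.
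\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.wall}]
Take $L=L_1\sqcup L_2$ with $\Sigma^+\subset L_1$. For $t>0$, apply Theorem~\ref{t.glue} with $\kappa=0$ and $A=\int_{L_1}\varphi\,dV\ne0$. Condition \eqref{e.balance} holds on $L_2$ as well, since $\int_L\varphi\,dV=0$. For $t<0$, apply the same argument to the family $(J_{-t},\omega,\Omega_{-t})$.
\end{proof}

\section{Examples}\label{s.ex}

We start with the Fermat quintic, where the dual graph is a single separating edge and a non-exact neck is needed.

\begin{proof}[Proof of Corollary~\ref{C.quintic}]
The Ricci-flat metric is unique in its K\"ahler class. It is therefore invariant under complex conjugation, under permutations of the coordinates and under $F=\operatorname{diag}(1,1,1,\zeta,\zeta^{-1})$. Normalize $\Omega$ so that $L_1$ is special Lagrangian. Since $\det F=1$, we have $F^*\Omega=\Omega$, and $L_2=F(L_1)$ is special Lagrangian too. We write its points as $F(x')$ with $x'\in L_1$.

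Suppose that $F(x')$ is a real point. If $(x_0',x_1',x_2')\ne0$, then $x_3'=x_4'=0$. Otherwise $x_3'=-x_4'\ne0$, which is impossible because $\zeta^2$ is not real. Hence
$$
 L_1\cap L_2=\Sigma=\{x\in L_1\ |\ x_3=x_4=0\}.
$$
The map $[x_i]\mapsto[x_i^5]$ is a homeomorphism from the pair $(L_1,\Sigma)$ onto a projective $3$-space and a line in it. So $\Sigma$ is a circle whose complement in $L_1$ is an open solid torus, and the same is true in $L_2$.

Let $y\in\Sigma$ and choose a real representative of $y$. The space $T_yQ$ is the orthogonal sum of the three eigenspaces of $F$, which are $T_y\Sigma\otimes\bbC$, $\bbC\pa_{z_3}$ and $\bbC\pa_{z_4}$. The vectors $\pa_{z_3}$ and $\pa_{z_4}$ have equal length, since exchanging $z_3$ and $z_4$ is an isometry fixing $y$. The normal planes to $\Sigma$ in $L_1$ and $L_2$ consist of the vectors $(x_3,x_4)$ and $(\zeta x_3',\zeta^{-1}x_4')$ respectively, with $x_i$ and $x_i'$ real. These planes are transverse, so $\Sigma$ is a nodal locus. The form $\omega$ pairs them by a non-zero multiple of
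$$
 x_3x_3'-x_4x_4'.
$$
Thus the gluing that defines $\hL$ identifies the direction $(x_3,x_4)$ with a direction such that $[x_3':-x_4']=[x_3:x_4]$.

It follows that the maps $[x_3:x_4]$ on $L_1\setminus\Sigma$ and $[x_3':-x_4']$ on $L_2\setminus\Sigma$ combine into a continuous map $\hL\to\RP^1$. It has degree $\pm2$ on the vanishing circle $\gamma$, so $[\gamma]\ne0$ in $H_1(\hL;\bbR)$, and Theorem~\ref{T.main} applies. Finally, $\hL$ is an oriented union of two solid tori with $b_1>0$, so it is $S^1\times S^2$.
\end{proof}

In the next example, it is the other vanishing cycle that makes the smoothing possible.

\begin{example}
Let $X=\bbC^3/\bbZ[i]^3=T^3\times iT^3$ be the square torus, and fix $0<c<1$. In $T^3$, consider the six circles
$$
 (*,0,0),\quad(c,*,0),\quad(c,c,*),\quad(*,c,c),\quad(0,*,c),\quad(0,0,*),
$$
where $*$ marks the free coordinate. Two of them meet only if they are consecutive in this cyclic order, and the six crossing points are distinct. Let $L_m$ be the product of the $m$-th circle with the coordinate $2$-torus of $iT^3$ orthogonal to it. Suitably oriented, the $L_m$ are flat special Lagrangian tori, and consecutive ones meet cleanly along a circle. The dual graph is a hexagon. By Corollary~\ref{C.connected}, $L_1\cup\dots\cup L_6$ is a limit of connected embedded special Lagrangians of the same flat torus.
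\end{example}

\appendix

\section{Lagrangian neighborhoods}\label{s.app}

Both statements below are standard consequences of the method of Weinstein \cite{Weinstein}. We include the proofs because we need a relative form and a uniform form. By a Lagrangian neighborhood of an immersed Lagrangian $N$, we mean a local symplectomorphism, from a neighborhood of the zero section of $T^*N$ to $X$, which extends the immersion.

\begin{lemma}\label{l.extend}
Let $N$ be closed and let $K\subset N$ be compact. A Lagrangian neighborhood defined over an open set containing $K$ agrees near $K$ with one defined over all of $N$.
\end{lemma}
\begin{proof}
Choose any Lagrangian neighborhood $\Psi_1$ of $N$. The given one is $\Psi_1\circ F$, where $F$ is a local symplectomorphism of $T^*N$ fixing the zero section pointwise. Let $m_s$ be multiplication by $s$ in the fibers. The maps $m_s^{-1}Fm_s$, $0<s\le1$, are symplectic, fix the zero section and extend smoothly by the identity at $s=0$. This path is generated by a time-dependent Hamiltonian vanishing to second order on the zero section. Multiply it by a cut-off function on $N$ equal to $1$ near $K$, and compose $\Psi_1$ with the resulting time-one map.
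\end{proof}

\begin{lemma}\label{l.uniform}
Let $N$ be an immersed Lagrangian in a K\"ahler manifold, and let $\rho>0$ be a continuous function on $N$. Suppose that, after magnification by $\rho(x)^{-1}$, the ambient structure and $N$ are bounded to all orders on a ball of fixed radius about $x$, uniformly in $x$, and that $\rho$ is comparable to $\rho(x)$ on this ball. Then $N$ has a Lagrangian neighborhood $\Psi$, defined on $\{|\xi|<c\rho\}$, whose vertical derivative along the zero section is $\xi\mapsto J\xi^\sharp$. The constant $c>0$, and the bounds on the derivatives of $\Psi$ after magnification, depend only on the bounds in the hypothesis.
\end{lemma}
\begin{proof}
Let $E(x,\xi)=\exp_x(J\xi^\sharp)$, and let $\omega_0$ be the canonical form of $T^*N$. The closed form $E^*\omega-\omega_0$ vanishes at every point of the zero section. Its primitive $\lambda$, obtained by integrating along the radial lines of the fibers, thus vanishes there to second order. Define $V_s$ by
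$$
 V_s\lrcorner\,\big((1-s)\omega_0+sE^*\omega\big)=-\lambda,
$$
let $\phi$ be its time-one flow, and set $\Psi=E\circ\phi$. Then $\Psi^*\omega=\omega_0$, and $d\phi$ is the identity along the zero section.

Each of these operations is local and commutes with rescaling. After magnification about $x$, all the data are uniformly bounded and $V_s=O(|\xi|^2)$. The flow therefore exists for unit time on a set $\{|\xi|<c\}$ of uniform size, with uniformly bounded derivatives.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Almgren} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem{Alston} G.~Alston, \emph{Floer cohomology of real Lagrangians in the Fermat quintic threefold}, arXiv:1010.4073.

\bibitem{BDLR} I.~Brunner, M.~R. Douglas, A.~Lawrence and C.~R\"omelsberger, \emph{D-branes on the quintic}, J. High Energy Phys. (2000), no.~8, 015.

\bibitem{Butscher} A.~Butscher, \emph{Regularizing a singular special Lagrangian variety}, Comm. Anal. Geom. \textbf{12} (2004), 733--791.

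\bibitem{Cox} R.~G. Cox, \emph{The motion of long slender bodies in a viscous fluid. Part 1. General theory}, J. Fluid Mech. \textbf{44} (1970), 791--810.

\bibitem{Friedman} R.~Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. \textbf{274} (1986), 671--689.

\bibitem{HL} R.~Harvey and H.~B. Lawson, Jr., \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem{Joyce3} D.~Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. III. Desingularization, the unobstructed case}, Ann. Global Anal. Geom. \textbf{26} (2004), 1--58.

\bibitem{Joyce5} D.~Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications}, J. Differential Geom. \textbf{63} (2003), 279--347; arXiv:math/0303272.

\bibitem{Lawlor} G.~Lawlor, \emph{The angle criterion}, Invent. Math. \textbf{95} (1989), 437--446.

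\bibitem{DLee} D.~A. Lee, \emph{Connected sums of special Lagrangian submanifolds}, Comm. Anal. Geom. \textbf{12} (2004), 553--579.

\bibitem{YLee} Y.-I. Lee, \emph{Embedded special Lagrangian submanifolds in Calabi-Yau manifolds}, Comm. Anal. Geom. \textbf{11} (2003), 391--423.

\bibitem{Li} Y.~Li, \emph{Uniqueness of tangent cones with immersed special Legendrian links}, arXiv:2610.10790.

\bibitem{MW} C.~Y. Mak and W.~Wu, \emph{Dehn twist exact sequences through Lagrangian cobordism}, Compos. Math. \textbf{154} (2018), 2485--2533; arXiv:1509.08028.

\bibitem{McLean} R.~C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998), 705--747.

\bibitem{Pozniak} M.~Po\'zniak, \emph{Floer homology, Novikov rings and clean intersections}, Northern California Symplectic Geometry Seminar, Amer. Math. Soc. Transl. Ser. 2, vol.~196, 1999, pp.~119--181.

\bibitem{Salur1} S.~Salur, \emph{A gluing theorem for special Lagrangian submanifolds}, arXiv:math/0108182.

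\bibitem{Salur2} S.~Salur, \emph{On constructing special Lagrangian submanifolds by gluing}, arXiv:math/0201217.

\bibitem{Weinstein} A.~Weinstein, \emph{Symplectic manifolds and their Lagrangian submanifolds}, Advances in Math. \textbf{6} (1971), 329--346.

\bibitem{Ye} G.~Ye, \emph{Special Lagrangians with cylindrical tangent cones}, arXiv:2604.21114.

\end{thebibliography}

\end{document}
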